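\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dotp}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}

\title{Optimal Dimensionality Reduction is Neither Sparse nor Fast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Any $n$ points in $\R^d$ can be mapped linearly into $O(\eps^{-2}\lg(2+\eps^2 n))$ dimensions with all distances preserved to within $1\pm\eps$ (Jain, 2026), and this is the best possible. Known sparse and fast Johnson-Lindenstrauss transforms use the larger dimension $\Theta(\eps^{-2}\lg n)$.

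We prove that efficiency has a price in dimension, and we determine that price. For $d\le n$ and $s\ge C\eps^{-1}\lg n$, the optimal dimension of matrices with $s$ non-zeros per column is
\[
\Theta\big(\min\{d,\ \eps^{-2}\lg(2+\eps^2n+n/s)\}\big).
\]
For matrices that can be applied with $T$ arithmetic operations, $n/s$ is replaced by $n^2/T$, up to a factor $\lg T$ inside the logarithm. In particular, for $\eps=\Theta(d^{-1/2})$ there are $d$ points in $\R^d$ for which every matrix of asymptotically optimal dimension needs $\Omega(d^2/\lg d)$ operations. This bound is unconditional and allows arbitrary real constants. The lower bounds come from a theorem about arbitrary, possibly non-linear, embeddings: a map described by $B$ bits needs $\Omega(\min\{d,\eps^{-2}\lg(n^2/B)\})$ dimensions.
\end{abstract}

\section{Introduction}

Dimensionality reduction replaces a set of high-dimensional vectors by shorter vectors with nearly the same geometry. A map $f:\R^d\to\R^m$ is an \emph{$\eps$-embedding} of $X\subset\R^d$ if
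\begin{equation}\label{eq:jl}
\forall x,y\in X:\quad \|f(x)-f(y)\|^2\in(1\pm\eps)\|x-y\|^2 ,
\end{equation}
where $\|\cdot\|$ is the Euclidean norm. When $f(x)=Ax$, we call $A$ an \emph{$\eps$-JL matrix} for $X$. Johnson and Lindenstrauss~\cite{JL84} showed that a random matrix with $m=O(\eps^{-2}\lg n)$ rows works for any $n$ points. Applying a dense matrix costs $\Theta(md)$ operations, and two lines of research have tried to lower this cost without increasing $m$.

The first line uses structured matrices. The FastJL transform of Ailon and Chazelle~\cite{AC09} has $O(\eps^{-2}\lg n)$ rows and runs in time $O(d\lg d+\eps^{-2}\lg^3n)$. It has been refined many times, see e.g.~\cite{JPSSS22,FHL22a}. Much less is known about lower bounds. Fandina, H{\o}gsgaard and Larsen~\cite{FHL22b} proved an $\Omega(m\lg m)$ bound for a restricted class of algorithms, and noted that nothing ruled out time $O(d)$ in general.

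The second line uses \emph{$s$-sparse} matrices, meaning matrices with at most $s$ non-zeros per column. Kane and Nelson~\cite{KN14} obtained $O(\eps^{-2}\lg n)$ rows with $s=O(\eps^{-1}\lg n)$. Nelson and Nguyen~\cite{NN13} showed that this sparsity can be improved by at most a factor $\lg(1/\eps)$ when $d\ge n$. H{\o}gsgaard, Kamma, Larsen, Nelson and Schwiegelshohn~\cite{HKLNS23} studied the case $d\ll n$. They reduced the sparsity to $O(\eps^{-1}(\lg n/\lg(1/\eps)+\lg^{2/3}n\lg^{1/3}d))$ and extended the lower bound to much smaller $d$.

\paragraph{The Optimal Dimension.}
All of these constructions aim at $\Theta(\eps^{-2}\lg n)$ rows. That is optimal for a random matrix drawn without looking at the points~\cite{JW13,KMN11}, but it is not the optimal dimension of the Johnson-Lindenstrauss lemma. For $d\le n$, the latter is
\begin{equation}\label{eq:opt}
\Theta\big(\min\{d,\ \eps^{-2}\lg(2+\eps^2n)\}\big).
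\end{equation}
The lower bound in~\eqref{eq:opt} holds for all maps and is due to Larsen and Nelson~\cite{LN17} and Alon and Klartag~\cite{AK17}. The upper bound was conjectured in~\cite{LN17} and recently proved by Jain~\cite{J26}, using a linear map that depends on the points. The two dimensions differ by a factor of up to $\lg n$. The question behind both lines of research is therefore still open in its literal form: can a sparse or fast matrix achieve the optimal dimension? We show that it cannot, and we find the best dimension that it can achieve.

\subsection{Main Results}

Throughout, $2\le d\le n$ and $0<\eps<\eps_0$. Here $\eps_0$ is a small absolute constant and $C$ is a large one. The embedding may depend on the point set in any way. Our first result gives the trade-off between sparsity and dimension.

\begin{theorem}\label{thm:sparse}
Let $s\ge C\eps^{-1}\lg n$. The least $m$ such that every set of at most $n$ points in $\R^d$ has an $s$-sparse $\eps$-JL matrix with $m$ rows is
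\[
\Theta\big(\min\{d,\ \eps^{-2}\lg(2+\eps^2n+n/s)\}\big).
\]
The lower bound holds for all $s\ge1$.
\end{theorem}

The formula interpolates between the theorem of Kane and Nelson, at small $s$, and that of Jain, at $s\ge\eps^{-2}$.

A dense matrix may still be fast, so a sparsity bound does not bound the embedding time. Our second result concerns time itself. A \emph{linear circuit} starts from the inputs $x_1,\dots,x_d$ and the constant $0$. Each gate computes $au+bv$, where $u,v$ are earlier values and $a,b$ are arbitrary reals. Any $m$ of the values may be declared to be the outputs. The depth and the size of the constants are unrestricted.

\begin{theorem}\label{thm:time}
Let $T\ge Cd\lg^2n$. Let $m$ be least such that every set of at most $n$ points in $\R^d$ has an $\eps$-JL matrix with $m$ rows that is computed by a linear circuit with at most $T$ gates. Then
\[
m=\Omega\Big(\min\Big\{d,\ \eps^{-2}\lg\Big(2+\eps^2n+\frac{n^2}{T\lg T}\Big)\Big\}\Big)
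\quad\text{and}\quad
m=O\Big(\min\Big\{d,\ \eps^{-2}\lg\Big(2+\eps^2n+\frac{n^2}{T}\Big)\Big\}\Big).
\]
\end{theorem}

The two bounds agree up to a constant factor whenever $T\le n^2/\lg^2n$. At the extreme end of the trade-off, the naive algorithm is nearly the best possible.

\begin{corollary}\label{cor:dense}
For every $K\ge1$ there are $a,c>0$ such that the following holds for all large $d$, with $\eps=a/\sqrt d$. There is a set of at most $d$ points in $\R^d$ for which every $\eps$-JL matrix with at most $K\eps^{-2}\lg(2+\eps^2d)$ rows has a column with $cd$ non-zeros, and cannot be computed with fewer than $cd^2/\lg d$ gates.
\end{corollary}

We know of no earlier superlinear bound on the embedding time that holds for unrestricted linear circuits.

\paragraph{Non-linear Embeddings.}
The resource behind both trade-offs is the amount of information that the embedding has about the points. Our third result shows this for arbitrary (Borel) maps.

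\begin{theorem}\label{thm:bits}
Let $B\ge1$, and let $\F$ be a family of at most $2^B$ maps $\R^d\to\R^m$ that contains an $\eps$-embedding of every set of at most $n$ points. Then
\[
m=\Omega\big(\min\{d,\ \eps^{-2}\lg(2+\eps^2n+n^2/B)\}\big).
\]
For $Cd\lg^3n\le B\le n^2/\lg n$, this bound is attained by a family of linear maps.
\end{theorem}

Thus the dimension $\eps^{-2}\lg n$ of oblivious embeddings cannot be improved by more than a constant factor, even with $n^{1.99}$ bits of advice about the points.

\paragraph{Scope.}
The terms $n/s$, $n^2/T$ and $n^2/B$ change the order of the dimension only when $\eps^2n\le n^{o(1)}$. In particular, we prove no time lower bound for matrices with $C\eps^{-2}\lg n$ rows, and we do not close the $\lg(1/\eps)$ gap in their sparsity. Our hard point sets are random rather than explicit.

\section{Technical Overview}

A random map into $\R^m$ distorts about $n^2e^{-\Theta(\eps^2m)}$ of the distances. All three theorems say that each distorted distance costs about one free parameter to repair.

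\paragraph{Upper Bound.}
We copy every coordinate into a few random blocks, which is an exact isometry, and then compress each block by a dense matrix. The compression is a random walk on the Gram matrix of the block, in the style of the Edge-Walk of Lovett and Meka~\cite{LM15}. The error on a vector is linear in the Gram matrix. We can therefore freeze an error once it becomes large, at the cost of one linear constraint. Eigenvalues that reach zero stay there, and this lowers the rank.

The difficulty is that a vector such as $e_1$ meets only few blocks, so its errors do not average out. We remove the diagonal contributions of all heavy coordinates by freezing them from the start. This is affordable because a subspace has few heavy coordinates, an observation used in~\cite{HKLNS23}.

\paragraph{Lower Bound.}
We take $2D$ Gaussian points in dimension $D=600m$. We show that a fixed map, linear or not, embeds them with probability at most $\exp(-\Omega(pD^2))$, where $p=e^{-O(1+\eps^2m)}$. A union bound then rules out every small family of maps.

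The main step shows that a $p$ fraction of the pairs is distorted inside every product of two large sets. Suppose not. As $m$ is much smaller than $D$, there are then two distant points whose images have nearly the same inner products with most other images. Their difference is nearly orthogonal to most of a large set, which contradicts Gaussian anti-concentration. The first half of this argument adapts the volumetric encoding of~\cite{LN17,AK17}. The second is related to the corruption bound for Gap-Hamming~\cite{CR12}. We pass from products of sets to random points by an exposure argument in the manner of Kleitman and Winston~\cite{KW82}.

\paragraph{Embedding Time.}
A circuit with $T$ gates has infinitely many choices of constants. After rounding, however, such circuits produce only $2^{O(T\lg T)}$ matrices, by a standard count of sign patterns. So $T$ gates are worth at most $O(T\lg T)$ bits.

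\section{Sparsity Upper Bound}\label{sec:upper}

In this section we prove the upper bound in Theorem~\ref{thm:sparse}. We begin with the tool that compresses the blocks.

\begin{definition}
Let $E_1,\dots,E_q$ be finite-dimensional Euclidean spaces. A \emph{test} is a sequence $\phi=(u_i,w_i)_{i\le q}$ with $u_i,w_i\in E_i$. Its \emph{weight}, and its \emph{error} under linear maps $A_i$ defined on the $E_i$, are
\[
\sigma(\phi)=\Big(\sum_i\|u_i\|^2\|w_i\|^2\Big)^{1/2},\qquad
\err(\phi)=\sum_i\big(\dotp{A_iu_i}{A_iw_i}-\dotp{u_i}{w_i}\big).
\]
\end{definition}

\begin{lemma}\label{lem:compress}
There is a constant $C_1$ with the following property. Let $b$ be a positive integer, let $\Phi$ be a set of at most $N$ tests, and let $\Phi_0\subseteq\Phi$ satisfy $|\Phi_0|\le b^2/200$. Assume that
\[
\theta:=C_1\sqrt{\ln(2+Nq/b^2)/b}\le 1/2 .
\]
Then there are linear maps $A_i:E_i\to\R^b$ such that $|\err(\phi)|\le\theta\sigma(\phi)$ for all $\phi\in\Phi$, and $\err(\phi)=0$ for all $\phi\in\Phi_0$.
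\end{lemma}

The case $q=1$, $\Phi_0=\emptyset$ is essentially Jain's theorem~\cite{J26}, which he also formulates as rank reduction for positive semidefinite matrices. We need the cancellation between blocks and the exact constraints. The lemma is proved at the end of the section.

\paragraph{Parameters.}
Let $\lambda=2+\eps^2n+n/s$ and $m_0=K\eps^{-2}\ln\lambda$, for a large constant $K$. We must achieve $O(\min\{d,m_0\})$ rows. If $m_0\ge d$, or if $n$ is bounded by a constant, we use the identity. If $\lambda\ge n^{1/10}$, then $\lg n=O(\lg\lambda)$ and we use the matrix of Kane and Nelson~\cite{KN14}. So assume that $n$ is large, $m_0<d\le n$ and $\lambda<n^{1/10}$. Put
\[
s_0=n/\lambda,\qquad g=\lceil 2m_0/s_0\rceil,\qquad r=\lceil200\lambda^2\rceil,\qquad b=\lfloor s_0/r\rfloor .
\]
Since $s_0\le\min\{s,\eps^{-2}\}\le m_0<n$, we have
\begin{equation}\label{eq:params}
g\le3\lambda,\qquad b\ge\frac{n}{402\lambda^3},\qquad rb\le s,\qquad m_0\le grb\le3m_0 .
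\end{equation}

\paragraph{The Construction.}
Choose $r$ independent, uniformly random functions $h_1,\dots,h_r:[d]\to[g]$. There are $q=rg$ blocks, indexed by pairs $i=(\rho,\beta)\in[r]\times[g]$. The space $E_i$ consists of the vectors supported on $h_\rho^{-1}(\beta)$. Let $x^i\in E_i$ be the restriction of $x/\sqrt r$ to this set. Then $\sum_i\|x^i\|^2=\|x\|^2$. Our matrix is
\[
Ax=(A_ix^i)_{i\le q},
\]
with maps $A_i:E_i\to\R^b$ to be supplied by Lemma~\ref{lem:compress}. It has $grb\le 3m_0$ rows, and it is $s$-sparse because every coordinate lies in $r$ blocks.

Let $V$ be the set of normalized differences of the input points, so that $|V|\le n^2$. Call a coordinate $j$ \emph{heavy for} $x\in V$ if $x_j^2\ge1/g$. Let $H$ be the set of coordinates that are heavy for some $x\in V$, and let $P$ be the orthogonal projection onto the span of $V$. For $x\in V$ we have $x_j^2=\dotp{x}{Pe_j}^2\le P_{jj}$. As $P$ has trace at most $n$, we get $|H|\le ng$, as in~\cite[Lemma~4]{HKLNS23}.

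We use two kinds of tests.
\begin{itemize}
\item For every $j\in H$ and each of the $r$ blocks containing $j$, a \emph{column test} has $(e_j,e_j)$ in that block and zeros elsewhere.
\item For $x\in V$, let $y^i$ consist of one entry of $x^i$ of largest magnitude if that coordinate is heavy for $x$, and let $y^i=0$ otherwise. The test $\phi_x$ is $(x^i-y^i,\,x^i+y^i)_{i\le q}$.
\end{itemize}
If all column tests have error zero, then $\|A_iy^i\|=\|y^i\|$ for every $i$, and hence
\begin{equation}\label{eq:errx}
\err(\phi_x)=\|Ax\|^2-1 .
\end{equation}

\begin{claim}\label{c:weight}
For every $x\in V$, $\Pr[\sigma(\phi_x)^2>20/q]\le e^{-r/(3g)}$.
\end{claim}

\begin{proof}
Fix a block $i=(\rho,\beta)$ and let $J=h_\rho^{-1}(\beta)$. Every $j$ in the support of $x^i-y^i$ either has $x_j^2<1/g$, or has $x_j^2\le x_k^2$ for some $k\in J\setminus\{j\}$. Splitting the following product into off-diagonal and diagonal terms gives
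\[
r^2\|x^i-y^i\|^2\|x^i\|^2\le2\sum_{j\ne k\in J}x_j^2x_k^2+\frac1g\sum_{j\in J}x_j^2 .
\]
Let $Y_\rho=\sum_{j\ne k}x_j^2x_k^2\,\mathbf 1[h_\rho(j)=h_\rho(k)]$. Since $\|x^i+y^i\|\le2\|x^i\|$, summing over the blocks yields
\[
\sigma(\phi_x)^2\le\frac4{r^2}\Big(2\sum_\rho Y_\rho+\frac rg\Big).
\]
The $Y_\rho$ are independent, lie in $[0,1]$ and have mean at most $1/g$. By the Chernoff bound, their sum is at most $2r/g$ except with probability $e^{-r/(3g)}$.
\end{proof}

By Claim~\ref{c:weight} and~\eqref{eq:params}, we can fix the $h_\rho$ so that at most $n^2e^{-22\lambda}\le b^2/400$ of the tests $\phi_x$ have $\sigma(\phi_x)^2>20/q$. Let $\Phi_0$ consist of these tests and all column tests. There are at most $ngr=O(n\lambda^3)$ column tests. This is also at most $b^2/400$, because $\lambda^9<n^{9/10}$ and $n$ is large.

In total there are at most $N=2n^2$ tests, and $Nq/b^2=O(\lambda^9)$. Hence $\theta=O(\sqrt{\ln\lambda/b})$, which is below $1/2$. The implied constants do not depend on $K$. Lemma~\ref{lem:compress} and~\eqref{eq:errx} now give, for every $x\in V$,
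\[
\big|\|Ax\|^2-1\big|\le\theta\sqrt{20/q}=O\big(\sqrt{\ln\lambda/m_0}\big)=O(\eps/\sqrt K).
\]
This is at most $\eps$ for large enough $K$, which proves the upper bound in Theorem~\ref{thm:sparse}.

\begin{proof}[Proof of Lemma~\ref{lem:compress}]
For every vector $v$ that occurs in block $i$ of some test, add a \emph{norm test} with $(v,v)$ in block $i$ and zeros elsewhere. Discard the tests of weight zero, whose error is always zero. At most $3Nq$ tests remain. For large $C_1$, the assumption $\theta\le1/2$ forces $b\ge20$. Let $R=1+\sum_i\dim E_i$, and fix a step size $0<\eta\le1/(10R^2)$.

Initially each $A_i$ is an isometry onto $\R^{\dim E_i}$. We treat the blocks one after another, and run \emph{rounds} on a block until its target dimension is at most $b$. Each test has a counter $Z(\phi)$, which starts at $0$ and is never reset. A test is \emph{frozen} if it lies in $\Phi_0$ or if $|Z(\phi)|\ge\theta\sigma(\phi)$. The process aborts if more than $b^2/100$ tests are frozen.

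\emph{A round.} Suppose that $A_i$ maps into $\R^k$ with $k>b$. We move a symmetric $k\times k$ matrix $S$, starting from $S=0$. Let $F$ be the span of the eigenvectors of $S$ with eigenvalue of absolute value less than $1-\eta k$. While $\dim F\ge k/4$, we take the following step.

Let $\mathcal L$ be the space of symmetric matrices $G$ with range in $F$ such that $\operatorname{tr}G=0$, $\operatorname{tr}(SG)=0$, and $\dotp{A_iu_i}{GA_iw_i}=0$ for every frozen test. Then
\[
\dim\mathcal L\ge k^2/32-b^2/100-2\ge k^2/64 .
\]
Take a basis $G_1,G_2,\dots$ of $\mathcal L$ that is orthonormal for the Frobenius inner product. Let $G=\eta\sum_l\xi_lG_l$ with fresh uniform signs $\xi_l$. Add $G$ to $S$, add $\dotp{A_iu_i}{GA_iw_i}$ to the counter of every test, and update $F$.

The step acts inside the $S$-invariant space $F$ and has norm at most $\eta k$. So $\|S\|\le1$ at all times. Each step increases $\|S\|_F^2$ by exactly $\eta^2\dim\mathcal L$, and $\|S\|_F^2\le k$. The round therefore has at most $64/(\eta^2k)$ steps.

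When the steps end, more than $3k/4$ eigenvalues have absolute value at least $1-\eta k$. Since $\operatorname{tr}S=0$, at most $k/(2-\eta k)\le k/1.9$ of these are positive. Thus $I+S$ has at least $k/5$ eigenvalues in $[0,\eta k]$. Replace them by $0$, write the resulting matrix as $Q^\top Q$ where $Q$ has at most $4k/5$ rows, and replace $A_i$ by $QA_i$. This ends the round.

\emph{The errors.} There are at most $R$ rounds in total. We show by induction that, at the start of each round,
\begin{equation}\label{eq:inv}
\|A_iv\|^2\le2\|v\|^2\quad\text{for every $i$ and every $v$ occurring in block $i$ of a test.}
\end{equation}
As long as~\eqref{eq:inv} holds, one step changes $Z(\phi)$ by at most $2\eta R\sigma(\phi)$, and frozen counters do not change. The change of $\err(\phi)$ during a round equals the change of $Z(\phi)$, apart from at most $2\eta R\sigma(\phi)$ caused by zeroing eigenvalues. So after each round
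\begin{equation}\label{eq:final}
|\err(\phi)|\le(\theta+4\eta R^2)\sigma(\phi)\ \text{ for all }\phi,\qquad
|\err(\phi)|\le4\eta R^2\sigma(\phi)\ \text{ for }\phi\in\Phi_0 .
\end{equation}
As $\theta+4\eta R^2\le1$, applying this to the norm tests gives~\eqref{eq:inv} for the next round.

\emph{The process need not abort.} A step on block $i$ changes $Z(\phi)$ by a sum of the signs $\xi_l$ with predictable coefficients. By Bessel's inequality and~\eqref{eq:inv}, the squares of these coefficients sum to at most $4\eta^2\|u_i\|^2\|w_i\|^2$. The dimensions $k$ of the rounds on one block satisfy $\sum1/k\le5/b$. Over the whole process, the squared coefficients therefore sum to at most $1280\,\sigma(\phi)^2/b$.

By the Azuma-Hoeffding inequality, a test outside $\Phi_0$ ends up frozen with probability at most $2\exp(-\theta^2b/2560)$. For large $C_1$, the expected number of such tests is at most
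\[
6Nq\,(2+Nq/b^2)^{-C_1^2/2560}<b^2/200 .
\]
Hence some run does not abort, and it produces maps that satisfy~\eqref{eq:final}. These maps have norm at most $2^{R/2}$, independently of $\eta$. A convergent subsequence as $\eta\to0$ gives the lemma.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

In this section we prove the lower bounds in Theorems~\ref{thm:sparse} and~\ref{thm:bits}. Fix $m\ge1$ and $0<\eps<1$, and set
\[
D=600m,\qquad t=\max\{1,\,54\eps\sqrt D\},\qquad \alpha=\Pr[|\mathcal N(0,1)|>12t],\qquad p=\alpha^2 .
\]
Standard tail estimates give $e^{-75t^2}\le\alpha\le e^{-72t^2}$, and so
\begin{equation}\label{eq:p}
\lg(1/p)=O(1+\eps^2m).
\end{equation}
For $f:\R^D\to\R^m$, write $\Delta_f(x,y)=|\dotp{f(x)}{f(y)}-\dotp xy|/\sqrt D$. Suppose that $f(0)=0$, that $f$ is an $\eps$-embedding of $\{0,x,y\}$, and that $\|x\|,\|y\|\le3\sqrt D$. By polarization,
\begin{equation}\label{eq:polar}
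\Delta_f(x,y)\le\frac{\eps(\|x\|^2+\|y\|^2+\|x-y\|^2)}{2\sqrt D}\le27\eps\sqrt D\le t/2 .
\end{equation}
All our hard instances come from the next lemma.

\begin{lemma}\label{lem:hard}
Assume $pD\ge1$, and let $\F$ be a family of at most $\exp(pD^2/10)$ maps $\R^D\to\R^m$. There are $D\times D$ matrices $X,Y$ of operator norm at most $3\sqrt D$, with columns $x_i$ and $y_j$, such that every $f\in\F$ has $\Delta_f(x_i,y_j)>t$ for more than $pD^2/16$ pairs $(i,j)$.
\end{lemma}

We first derive the lower bounds, and then return to the lemma.

\begin{lemma}\label{lem:cons}
\begin{enumerate}
\item[(a)] Let $B\ge1$. If a family of at most $2^B$ maps $\R^D\to\R^m$ contains an $\eps$-embedding of every set of at most $2D+1$ points, then $B\ge p^2D^2/10$.
\item[(b)] There is a set of at most $3D+1$ points in $\R^D$ for which every $\eps$-JL matrix with $m$ rows has a column with at least $p^2D$ non-zeros.
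\end{enumerate}
\end{lemma}

\begin{proof}
(a) The claim is trivial if $pD<1$. Otherwise, translate each map so that $f(0)=0$. If $B<pD^2/10$, then Lemma~\ref{lem:hard} and~\eqref{eq:polar} show that no map in the family is an $\eps$-embedding of the set formed by $0$, the $x_i$ and the $y_j$.

(b) If $p^2D\le1$, the set $\{0,e_1\}$ works. Otherwise let $s=\lfloor p^2D\rfloor\le m$ and $\delta=p/\sqrt D$. Let $\F$ be the family of $s$-sparse $m\times D$ matrices with entries in $\delta\mathbb Z$ and columns of norm at most $2$. A column is specified by an $s$-subset of $[m]$ and an integer point in an $s$-dimensional ball of radius $2/\delta\ge\sqrt s$. By volume, the number of choices is at most
\[
(em/s)^s\big(13/(\delta\sqrt s)\big)^s\le\big(D/(sp)\big)^{2s}.
\]
Hence $\ln|\F|\le2Ds\ln(D/(sp))\le6p^2D^2\ln(1/p)\le pD^2/10$. Apply Lemma~\ref{lem:hard}, and take the set consisting of $0$, $e_1,\dots,e_D$, the $x_i$ and the $y_j$.

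Suppose that $A$ is an $s$-sparse $\eps$-JL matrix for this set. Its columns $a_j$ have $\|a_j\|^2\le2$. Round its non-zero entries independently and without bias to adjacent multiples of $\delta$. This gives a matrix $A'$ with columns $a_j+z_j$, where $\|z_j\|\le\delta\sqrt s\le p$. Thus $A'\in\F$.

Let $M=A'^\top A'-A^\top A$. Its diagonal entries are at most $4p$ in absolute value. For $j\ne k$, the entry $M_{jk}=\dotp{a_j}{z_k}+\dotp{z_j}{a_k}+\dotp{z_j}{z_k}$ is a sum of three uncorrelated terms of mean zero. So $\E M_{jk}^2\le\delta^2+s\delta^4/16\le2\delta^2$. We may therefore fix a rounding with $\|M\|_F^2\le18p^2D$, and then
\[
\|X^\top MY\|_F^2\le81D^2\cdot18p^2D .
\]
It follows that $|x_i^\top My_j|>\sqrt D/2$ for at most $5832p^2D^2\le pD^2/16$ pairs. By~\eqref{eq:polar}, all other pairs have $\Delta_{A'}(x_i,y_j)\le t/2+1/2\le t$. This contradicts Lemma~\ref{lem:hard}.
\end{proof}

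\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:sparse} and~\ref{thm:bits}]
Suppose that dimension $m$ suffices. If $m=\Omega(d)$ we are done. So we may assume $3D+1\le d\le n$ and identify $\R^D$ with the first $D$ coordinates of $\R^d$. By the lower bound in~\eqref{eq:opt}, we may also assume $\eps^2m\ge c\lg(2+\eps^2n)\ge c$ for a constant $c>0$. Then $n/m\le\eps^2n/c$. Together with~\eqref{eq:p}, this gives
\begin{equation}\label{eq:three}
\lg(2+\eps^2n)+\lg(n/m)+\lg(1/p)=O(\eps^2m).
\end{equation}
By Lemma~\ref{lem:cons}, $n/s\le p^{-2}(n/m)$ in Theorem~\ref{thm:sparse}, and $n^2/B\le p^{-2}(n/m)^2$ in Theorem~\ref{thm:bits}. Both lower bounds now follow from~\eqref{eq:three}.
\end{proof}

It remains to prove Lemma~\ref{lem:hard}. Let $\gamma$ be the standard Gaussian measure on $\R^D$, and put
\[
z(x,y)=\dotp xy/\sqrt D,\qquad L=\alpha D/32 .
\]
Note that $L\ge4pD\ge4$. A probability measure on $\R^D$ is \emph{dense} if its density with respect to $\gamma$ is at most $e^L$. Our first claim says that a dense measure has Gaussian-sized tails in every direction that is far from one fixed subspace.

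\begin{claim}\label{c:tails}
For every dense $\nu$ there is a subspace $W$ of dimension less than $D/2$ such that every $w$ with $\dist(w,W)\ge\sqrt D/4$ satisfies $\Pr_{y\sim\nu}[|z(w,y)|>3t]\ge\alpha/4$.
\end{claim}

\begin{proof}
If not, we can greedily choose $w_1,\dots,w_{D/2}$ that all violate the last inequality, each at distance at least $\sqrt D/4$ from the span of the earlier ones. Let $N(y)$ count the indices $l$ with $|z(w_l,y)|>3t$. By Markov's inequality, $\nu(N\le\alpha D/4)\ge1/2$.

Under $\gamma$, and conditioned on its predecessors, $z(w_l,y)$ is Gaussian with standard deviation at least $1/4$. Whatever its mean, it exceeds $3t$ in absolute value with probability at least $\alpha$. So $N$ stochastically dominates a binomial variable with mean $\alpha D/2$, and the Chernoff bound gives $\gamma(N\le\alpha D/4)\le e^{-\alpha D/16}=e^{-2L}$. As $\nu$ is dense, we get $1/2\le e^{-L}$, a contradiction.
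\end{proof}

Now fix a map $f:\R^D\to\R^m$. Call a pair $(x,y)$ \emph{bad} if $\Delta_f(x,y)>t$ or $|z(x,y)|>60t$.

\begin{claim}\label{c:rect}
If $\mu$ and $\nu$ are dense, then $(x,y)\sim\mu\times\nu$ is bad with probability at least $p$.
\end{claim}

\begin{proof}
Suppose not. Let $\ell=\lceil32D/\alpha\rceil$, and draw $y_1,\dots,y_\ell\sim\nu$ and $x,x'\sim\mu$, all independently. Call $x$ \emph{regular} if the set $J$ of indices $l$ for which $(x,y_l)$ is bad has size at most $2p\ell$. This happens with probability at least $1/2$.

Condition on $y_1,\dots,y_\ell$. For each $J\subseteq[\ell]$, consider the vectors $(\dotp a{f(y_l)}/\sqrt D)_{l\notin J}$ with $a\in\R^m$. They form a subspace of dimension at most $m$. Its $\ell_\infty$-ball of radius $61t$ has a $t/2$-net in the $\ell_\infty$-norm with at most $245^m\le e^{D/100}$ points, and we fix one. If $x$ is regular with set $J$, then the vector given by $a=f(x)$ lies in this ball. We \emph{label} $x$ by $J$ and a nearest net point.

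The number of possible sets $J$ is at most $(e/(2p))^{2p\ell}\le e^{D/100}$, since $2p\ell\le66\alpha D$ and $\alpha\le e^{-72}$. So there are at most $e^{D/50}$ labels. Let $\mathcal E$ be the event that $x$ and $x'$ are regular and have the same label. Applying Cauchy-Schwarz, first to the labels and then to the choice of the $y_l$, gives
\[
\Pr[\mathcal E]\ge\tfrac14e^{-D/50}.
\]

On $\mathcal E$ we have $|z(x-x',y_l)|\le3t$ for all but $2p\ell\le\alpha\ell/8$ indices $l$. Let $W$ be the subspace from Claim~\ref{c:tails}. For fixed $x,x'$ with $\dist(x-x',W)\ge\sqrt D/4$, the Chernoff bound shows that this happens with probability at most $e^{-\alpha\ell/32}\le e^{-D}$.

Finally, let $k=\dim W^\perp\ge D/2$. A ball of squared radius $D/16\le k/8$ in $W^\perp$ has Gaussian measure at most $(e^{7/8}/8)^{k/2}\le e^{-0.3D}$. Since $\mu$ is dense,
\[
\Pr[\dist(x-x',W)<\sqrt D/4]\le e^{L-0.3D}\le e^{-D/4}.
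\]
Altogether $\frac14e^{-D/50}\le e^{-D}+e^{-D/4}$, which is false for $D\ge600$.
\end{proof}

\begin{claim}\label{c:expose}
Draw $x_1,\dots,x_D,y_1,\dots,y_D\sim\gamma$ independently, and let $N$ be the number of bad pairs $(x_i,y_j)$. Then $\Pr[N\le pD^2/8]\le2e^{-pD^2/8}$.
\end{claim}

\begin{proof}
Let $\omega_j(x)=2^{-k}$, where $k$ is the number of bad pairs among $(x,y_1),\dots,(x,y_j)$. Let $M_j=\int\omega_j\,d\gamma$. Then $1=M_0\ge M_1\ge\dots\ge M_D$, and $\E[2^{-N}]=\E[M_D^D]$. Call step $j$ \emph{slow} if $M_{j-1}\ge e^{-L}$ and $M_j>(1-p/2)M_{j-1}$.

Condition on $y_1,\dots,y_{j-1}$, and suppose that $M_{j-1}\ge e^{-L}$. The measure $\mu$ with density $\omega_{j-1}/M_{j-1}$ is then dense. Step $j$ is slow exactly when $y_j$ lies in
\[
U=\{y:\ \Pr_{x\sim\mu}[(x,y)\text{ is bad}]<p\}.
\]
If $\gamma(U)\ge e^{-L}$, then $\gamma$ conditioned on $U$ is dense, which contradicts Claim~\ref{c:rect}. So every step is slow with conditional probability less than $e^{-L}$.

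The probability of at least $D/2$ slow steps is therefore at most $2^De^{-LD/2}\le e^{-pD^2}$. With fewer slow steps, $M_D\le\max\{e^{-L},(1-p/2)^{D/2}\}\le e^{-pD/4}$. Hence $\E[2^{-N}]\le2e^{-pD^2/4}$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hard}]
Let $X$ and $Y$ have independent standard Gaussian entries. Each has norm at most $3\sqrt D$ except with probability $e^{-D/2}$~\cite{DS01}. By Claim~\ref{c:expose} and a union bound, every $f\in\F$ has more than $pD^2/8$ bad pairs, except with probability $2e^{-pD^2/40}\le2e^{-15}$.

A given pair has $\|x_i\|\le3\sqrt D$ and $|z(x_i,y_j)|>60t$ with probability at most $2e^{-200t^2}\le p/100$. So there are at most $pD^2/16$ such pairs, except with probability $0.16$. Some choice of $X$ and $Y$ avoids all these exceptions, and it has the required properties.
\end{proof}

\section{Embedding Time}\label{sec:time}

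In this section we prove Theorem~\ref{thm:time}, Corollary~\ref{cor:dense} and the upper bound in Theorem~\ref{thm:bits}. We need a standard counting fact, whose proof is in Appendix~\ref{sec:count}.

\begin{lemma}\label{lem:count}
Let $m\le d\le T$ and $d\ge2$. There is a family of $2^{O(T\lg T)}$ matrices such that the following holds. Every $m\times d$ matrix that has entries in $[-2,2]$ and is computed with at most $T$ gates is within operator norm $d^{-2}$ of a member of the family.
\end{lemma}

We keep the notation of Section~\ref{sec:lower}.

\begin{lemma}\label{lem:gates}
There are an absolute constant $c>0$ and a set of at most $3D+1$ points in $\R^D$ with the following property. If an $\eps$-JL matrix for this set has $m$ rows and is computed with at most $T$ gates, where $T\ge D$ is an integer, then $T\lg T>cp^2D^2$.
\end{lemma}

\begin{proof}
Let $T_0$ be the largest positive integer with $T_0\lg T_0\le cp^2D^2$. If $T_0<D$, there is nothing to prove. Otherwise $pD\ge1$, and for small $c$ the family given by Lemma~\ref{lem:count} for $T_0$ gates and $D$ columns has at most $\exp(pD^2/10)$ members. Apply Lemma~\ref{lem:hard} to it, and take the set consisting of $0$, $e_1,\dots,e_D$, the $x_i$ and the $y_j$.

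An $\eps$-JL matrix $A$ for this set has entries in $[-2,2]$. If it is computed with at most $T_0$ gates, then some $A'$ in the family has $\|A'-A\|\le D^{-2}$. The vectors $x_i,y_j$ and their images under $A$ have norm at most $5\sqrt D$. So passing from $A$ to $A'$ changes each inner product between images by less than $1$. By~\eqref{eq:polar}, $\Delta_{A'}(x_i,y_j)\le t$ for all pairs, which contradicts Lemma~\ref{lem:hard}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
We may take $T$ to be an integer. For the lower bound, we may again assume that $3D+1\le d$ and that~\eqref{eq:three} holds. Setting the last $d-D$ inputs to zero does not enlarge a circuit. So Lemma~\ref{lem:gates} gives $n^2/(T\lg T)=O(p^{-2}(n/m)^2)$, and the bound follows from~\eqref{eq:three}.

For the upper bound, the identity suffices if $n$ is bounded or $\eps^2n\le1$, so assume otherwise. If $T\le n^{1.9}$, we are allowed $O(\min\{d,\eps^{-2}\lg n\})$ rows. We use the identity when $\eps^{-2}\lg n\ge d$. Otherwise we use FastJL~\cite{AC09}, which has $O(d\lg d+\eps^{-2}\lg^3n)=O(d\lg^2n)$ gates.

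If $T>n^{1.9}$, let $s=\lfloor T/d\rfloor$. Then $s\ge C\eps^{-1}\lg n$ and $n/s\le2n^2/T$. The matrix of Theorem~\ref{thm:sparse} has the required number of rows, and it is computed with at most $ds\le T$ gates.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Choose $a$ so that $Ka^{-2}\lg(2+a^2)\le1/4000$, and let $m=\lfloor d/4000\rfloor$. Any matrix as in the statement can be padded with zero rows to have $m$ rows. By~\eqref{eq:p}, $p$ is bounded below by a constant that depends only on $K$. The union of the sets from Lemma~\ref{lem:cons}(b) and Lemma~\ref{lem:gates} has at most $6D+2\le d$ points, and it has both properties.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:bits}]
We may assume $\eps>d^{-1/2}$, as otherwise the identity suffices. Let $T=\lfloor cB/\lg n\rfloor$, with $c$ so small that the family of Lemma~\ref{lem:count} has at most $2^B$ members. Given a point set, add $0,e_1,\dots,e_d$ to it and apply Theorem~\ref{thm:time} with $3n$ and $\eps/2$ in place of $n$ and $\eps$. This is allowed if the constant $C$ in Theorem~\ref{thm:bits} is large enough.

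The resulting matrix has entries in $[-2,2]$, and we may assume that it has at most $d$ rows. A member of the family within distance $d^{-2}$ of it is an $\eps$-JL matrix, since $3d^{-2}\le\eps/2$. Finally, $B\le n^2/\lg n$ gives $n^2/T=O((n^2/B)^2)$, so the number of rows is as claimed.
\end{proof}

\appendix

\section{Counting Circuits}\label{sec:count}

We use Warren's theorem in the form of~\cite[Theorem~6.2.1]{Mat02}: $M$ real polynomials of degree at most $\Delta$ in $k$ variables, where $2\le k\le M$, have at most $(50\Delta M/k)^k$ sign patterns in $\{-,0,+\}^M$.

\begin{proof}[Proof of Lemma~\ref{lem:count}]
We may assume that $T$ is an integer and that the circuit has exactly $T$ gates. There are at most $(T+d+1)^{2T+m}=2^{O(T\lg T)}$ ways to choose the operands and the outputs. Fix one of them. Every entry of the computed matrix is then a polynomial of degree at most $T$ in the $2T$ constants.

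Round each entry down to a multiple of $d^{-3}$. This changes the matrix by at most $d^{-2}$ in operator norm. For matrices with entries in $[-2,2]$, the outcome is determined by comparing each entry with each multiple of $d^{-3}$ in $[-2,2]$. It is thus determined by the signs of at most $5d^5$ polynomials. Applying Warren's theorem with $M=5d^5+2T$ shows that there are $2^{O(T\lg T)}$ outcomes. We let the family consist of all outcomes, over all choices of operands and outputs.
\end{proof}

\end{document}
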